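# List Decoding and Max Load of Random Lattices

Claude

*Autonomous unpublished manuscript*

## Abstract

For every convex body $K\subset\mathbb R^n$ of volume at most one, we determine up to absolute constants how many points of a Haar-random lattice of covolume one fit in a translate of $K$.

1. **List decoding.** At gap $\delta$ from capacity, a random lattice has list size $\Theta(\ln(1/\delta)/\delta)$ in every norm, and $(\frac12+o(1))\ln(1/\delta)/\delta$ in the Euclidean norm. The best previous bound for lattices, due to Zhang and Vatedka [*IEEE Trans. Inf. Theory* 2022], was exponential in $1/\delta$. They obtained a polynomial bound under a number-theoretic conjecture.

2. **Max load.** If $K$ has volume one, its fullest translate contains $\Theta(n)$ lattice points. The previous upper bound was $n^{3+o(1)}$, from the smooth covering theorem of Ordentlich, Regev, and Weiss.

Kumar and Mon recently proved the corresponding theorems over $\mathbb F_q$, at the cost of a factor that grows with $q$. Over the reals no such factor can be afforded. We instead prove a structure theorem: apart from a few points, the lattice points in a translate of $K$ form an affinely independent set together with some reflections of it.

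## 1 Introduction

A lattice is to $\mathbb R^n$ what a linear code is to $\mathbb F_q^n$. Kumar and Mon [KM26] showed that a random subspace over $\mathbb F_q$ crowds into the translates of a fixed set little more than a fully random set does. This gave them nearly optimal list sizes for random linear codes and nearly optimal max loads for linear hashing, up to a factor of roughly $q$. We study the same two questions when the alphabet is the real line.

Throughout, $\Lambda\subset\mathbb R^n$ is a lattice of covolume one, drawn from the Haar probability measure on $\mathrm{SL}_n(\mathbb R)/\mathrm{SL}_n(\mathbb Z)$. Both questions concern the quantity
$$M(K,\Lambda):=\max_{x\in\mathbb R^n}|\Lambda\cap(x+K)|,$$
where $K$ is a convex body.

### 1.1 List Decodability of Random Lattices

Suppose a lattice point is transmitted and an adversary adds an error from $-K$. Then $M(K,\Lambda)$ is the worst-case list size. The average translate of $K$ contains $\operatorname{vol}(K)$ lattice points, so *capacity* is at volume one. We say that the *gap to capacity* is $\delta$ when $\operatorname{vol}(K)=e^{-\delta n}$.

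For Euclidean errors, unstructured random codes have list size $O(\ln(1/\delta)/\delta)$. Zhang and Vatedka [ZV22] asked how lattices compare. They proved a bound exponential in $1/\delta$ for Construction A lattices. They also showed that a conjecture on lattice point counts would give a polynomial bound for Haar-random lattices.

**Table 1.** List sizes for Euclidean errors at gap $\delta$.

| Source | Ensemble | List size |
|---|---|---|
| see [ZV22] | random spherical codes | $O(\ln(1/\delta)/\delta)$ |
| [ZV22] | Construction A lattices | $\exp(O(\ln^2(1/\delta)/\delta))$ |
| [ZV22], conditional | Haar lattices | $\mathrm{poly}(1/\delta)$ |
| **this work** | Haar lattices | $(\frac12+o(1))\ln(1/\delta)/\delta$ |

### 1.2 Max Load

The quotient map $\mathbb R^n\to\mathbb R^n/\Lambda$ is a random linear hash function, and $M(K,\Lambda)$ is its max load on the key set $K$. The case $\operatorname{vol}(K)=1$ corresponds to having as many balls as bins. In geometric language, $M(K,\Lambda)$ is the multiplicity of the arrangement $\Lambda+K$.

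Erdős and Rogers [ER62] constructed coverings by translates of $K$ with multiplicity $O(n\ln n)$, but their translates do not form a lattice. For random lattices, Ordentlich, Regev, and Weiss [ORW25] proved that a body of volume $n^{3+o(1)}$ covers space almost evenly. In particular, $M(K,\Lambda)\le n^{3+o(1)}$ at volume one.

Their method, introduced in [ORW22], discretizes at scale $1/q$ and applies a Kakeya or Furstenberg bound over $\mathbb F_q$. Discretizing inflates the volume by about $e^{n/q}$, so $q$ must be at least of order $\min\{n,1/\delta\}$. Along this route, even the bound of [KM26] loses a polynomial factor.

### 1.3 Our Results

Write $\lambda(\delta):=\ln(1/\delta)/\delta$, with $\lambda(0)=\infty$. The letters $c,C$ denote positive absolute constants.

**Theorem 1.1.** *Let $n\ge C$ and $0\le\delta\le1/2$, and let $K\subset\mathbb R^n$ be a convex body of volume $e^{-\delta n}$. With probability at least $1-e^{-cn}$,*
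$$c\cdot\min\{n,\lambda(\delta)\}\ \le\ M(K,\Lambda)\ \le\ C\cdot\min\{n,\lambda(\delta)\}.$$

The body need not be symmetric, and $\delta$ may depend on $n$. For $\delta>1/2$, monotonicity gives $M(K,\Lambda)=\Theta(1)$.

**List decoding.** When the list size is small compared with $n$, we determine it within a factor of two for every body, and asymptotically for the ball.

**Theorem 1.2.** *For every $\eta>0$ there is $\delta_0>0$ such that the following holds. Let $0<\delta\le\delta_0$ and $\lambda(\delta)\le\delta_0n$, and let $K\subset\mathbb R^n$ be a convex body of volume $e^{-\delta n}$. With probability at least $1-e^{-cn}$,*
$$(\tfrac12-\eta)\lambda(\delta)\le M(K,\Lambda)\le(1+\eta)\lambda(\delta).$$
*If $K$ is a Euclidean ball, the upper bound improves to $(\frac12+\eta)\lambda(\delta)$.*

In particular, when $k\to\infty$ and $k=o(n)$, every convex body has a $k$-fold lattice packing of density at least $k^{-(1+o(1))n/k}$.

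**Linear hashing.** Theorem 1.1 also gives a max load bound over large prime fields that is independent of the field size, provided the keys are the integer points of a convex body (Corollary 3.1). Some assumption on the keys is necessary, since arbitrary key sets over $\mathbb F_q$ can force expected max load $\Omega(q^{1/3})$ [ADM+99].

**What remains open.** Our bounds are combinatorial, and we give no efficient decoder. We do not determine $M(K,\Lambda)$ when $\operatorname{vol}(K)$ grows with $n$. We also do not address the factor $q$ for Hamming balls in [KM26].

### 1.4 Related Work

Rogers [Rog55, Rog56] computed moments of lattice point counts by sorting tuples according to their linear relations. His method underlies Poisson limit theorems for the points in one fixed set, such as [Söd11]. Controlling all translates at once requires tuples of length up to about $n$, and events of probability as small as $n^{-n}$.

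Over finite fields, the idea of bounding list size by showing that linearly dependent lists are rare is due to Guruswami, Håstad, and Kopparty [GHK11]. Yuan and Zhu [YZ26] and Silas [Sil26] recently found the sharp leading constant for each fixed field and radius. Our lower bound follows the second moment approach used for codes in [MRR+20, GLM+22].

### 1.5 Proof Overview

Call a subset of $\Lambda$ a *cluster* if it lies in a translate of $K$. Its *rank* is the size of its largest affinely independent subset.

**Independent points.** The expected number of independent clusters of size $r$, up to translation, is at most $(er)^n\operatorname{vol}(K)^{r-1}/r!$. The factor $(er)^n$ pays for the choice of the translate. This bounds the rank by $O(\lambda(\delta))$. However, a packing argument only shows that a cluster of rank $r$ has at most $C^r$ points. We improve this to $2r+O(\sqrt r)$.

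**Dependent points.** By the sharp form of Young's inequality, a linear combination of independent random points of $K$ is exponentially unlikely to land in a given translate of $K$. If these savings multiplied, $O(\ln r)$ dependent points would outweigh $(er)^n$. There are two difficulties: relations may overlap, and there are exponentially many long relations to consider.

We deal with them in two stages. First, $k$ relations that remain independent on each of $j$ disjoint sets of variables save a factor $(e/j)^{nk/2}$. For large $j$ this beats the number of such systems. Once they are excluded, linear algebra shows that every point satisfies a *short* relation modulo a subspace of small dimension. Second, we greedily arrange short relations in triangular form, where their savings do multiply. The greedy process must stop quickly, and the only relations left are reflections.

**Lower bound.** The variance of a weighted count of clusters is a sum over the possible relations between two clusters. We bound it using the same linear algebra and the Brascamp–Lieb inequality (Appendix A).

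## 2 The Structure of Clusters

In this section $n$ is larger than an absolute constant, and $K$ is a convex body of volume $V\le1$.

### 2.1 Preliminaries

**Fact 2.1** (Mean value formula [Sie45, Rog55]). *For $1\le d\le n-1$ and Borel $f\ge0$,*
$$\mathbb E\sum_{\substack{v_1,\dots,v_d\in\Lambda\\ \text{linearly independent}}}f(v_1,\dots,v_d)=\int_{(\mathbb R^n)^d}f.$$

**Fact 2.2** (Sharp Young inequality [Bec75, BL76]). *Let $p'$ be the conjugate exponent of $p$, and let $\mathsf B_p^2=p^{1/p}/(p')^{1/p'}$, with $\mathsf B_1=1$. If $\sum_i1/p_i'=1/q'$, then for functions on $\mathbb R^D$,*
$$\|f_1*\dots*f_j\|_q\le\Big(\mathsf B_{q'}\prod_i\mathsf B_{p_i}\Big)^D\prod_i\|f_i\|_{p_i}.$$

We use two special cases.

**Corollary 2.3.**

*(a) Let $j\ge3$. A sum of independent uniform points of sets $S_1,\dots,S_j\subset\mathbb R^D$ has density at most $\theta_j^D\prod_i\operatorname{vol}(S_i)^{-1/j}$, where $\theta_3=\sqrt3/2$ and $\theta_j\le\sqrt{e/j}$.*

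*(b) Let $S\subset\mathbb R^n$ and $g=(1_S*1_{\pm S})/\operatorname{vol}(S)$. For $q\ge2$ we have $\int g^q\le(e/q)^{n/2}\operatorname{vol}(S)$.*

*Proof.* Note that $\mathsf B_{q'}^{2q}=(1+\frac1{q-1})^{q-1}/q\le e/q$. For (a), bound the $L^\infty$ norm with every $p_i=j'$. For (b), take $2/p=1+1/q$ and use $\mathsf B_p\le1$ for $1\le p\le2$. ∎

For an integer $2\le t\le n$, let $K_t=(1+1/t)K$ and $V_t=\operatorname{vol}(K_t)$. Define
$$g_t^-(v)=\frac{\operatorname{vol}(K_t\cap(v+K_t))}{V_t},\qquad g_t^+(v)=\frac{\operatorname{vol}(K_t\cap(v-K_t))}{V_t}.$$
Fix $\gamma=2^{-1/1100}$. The sets of *popular differences* and *popular sums* are $W_t^{\mp}=\{v:g_t^\mp(v)\ge\gamma^n\}$. Put
$$W_t=W_t^-\cup(W_t^+-W_t^+).$$
Let $\mathcal E$ be the event that no nonzero vector of $\Lambda$ lies in any $W_t$.

**Lemma 2.4.** *We have $\Pr[\mathcal E]\ge1-2n\cdot0.6^n$. On $\mathcal E$, a cluster of rank $r$ has at most $2000^r$ points.*

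*Proof.* Corollary 2.3(b) with $q=1100$ gives
$$\operatorname{vol}(W_t^\pm)\le2^n\,20^{-n}\,V_t\le0.15^n.$$
The set $W_t^+$ is convex by the Brunn–Minkowski inequality. The Rogers–Shephard inequality [RS57] therefore gives $\operatorname{vol}(W_t^+-W_t^+)\le4^n\operatorname{vol}(W_t^+)\le0.6^n$. The first claim follows from Fact 2.1.

Let $v=(a-a')/2000$ with $a,a'\in K_t$. Then $K_t\cap(v+K_t)$ contains $(1-\frac1{2000})K_t+\frac a{2000}$, and $1-\frac1{2000}>\gamma$. Hence $(K-K)/2000\subseteq W_t^-$. On $\mathcal E$, distinct points of a cluster are therefore incongruent modulo $2000\Lambda$. Their differences lie in a sublattice of rank $r-1$, which proves the second claim. ∎

### 2.2 Counting Patterns

A pattern records the affine relations among the points of a cluster.

**Definition 2.5.** A *pattern* of rank $r$ consists of a group $\Gamma\cong\mathbb Z^r$, a homomorphism $\deg:\Gamma\to\mathbb Z$, and a finite generating set $P\subset\deg^{-1}(1)$. Write $\Gamma_0=\ker(\deg)$.

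A *copy* of $P$ is a homomorphism $\varphi:\Gamma\to\Lambda$ that is injective on $\Gamma_0$ and maps $P$ into a translate of $K$. We identify copies that agree on $\Gamma_0$, that is, copies that differ by a translation.

Every cluster $X$ is a copy of the pattern formed by the vectors $\hat x=(x,1)$, for $x\in X$.

A *basis* is a linearly independent set $B\subseteq P$ of size $r$. Let $m_B$ be the index in $\Gamma$ of the group generated by $B$. Expanding $P\setminus B$ in this basis gives a rational $k\times r$ matrix $A$, where $k=|P|-r$. The matrix determines the pattern, because $\Gamma$ is generated by $\mathbb Z^r$ and the rows of $A$. We record two properties.

- Every minor of $A$ is an integer multiple of $1/m_B$, since $\Gamma$ has covolume $1/m_B$ in these coordinates.
- If $B$ maximizes $m_B$, then all entries of $A$ lie in $[-1,1]$ by Cramer's rule. We call a matrix with such entries *reduced*.

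Give $\operatorname{Hom}(\Gamma,\mathbb R^n)$ the Lebesgue measure defined by any $\mathbb Z$-basis of $\Gamma$. Let $\mathcal A_t$ be the set of $\varphi$ such that $\varphi(P)\subseteq K_t$ and $\varphi(\Gamma_0\setminus\{0\})$ avoids $W_t$. The *weight* of $P$ is $w_t(P)=\operatorname{vol}(\mathcal A_t)/V_t^r$. By a change of variables, for every basis $B$,
$$w_t(P)=m_B^{-n}\,\Pr[\varphi\in\mathcal A_t],\tag{1}$$
where the points $\varphi(b)$, $b\in B$, are independent and uniform in $K_t$.

**Lemma 2.6** (Expected number of copies). *Let $P$ have rank $r$, with $2\le r\le t\le n$. Then*
$$\mathbb E\big[1_{\mathcal E}\cdot\#\{\text{copies of }P\}\big]\le(et)^n\,V^{r-1}\,w_t(P).$$
*If $K$ is a Euclidean ball and $|P|\le2n$, then $(et)^n$ may be replaced by $(C\sqrt t)^n$.*

*Proof.* Let $D\subset\operatorname{Hom}(\Gamma_0,\mathbb R^n)$ consist of the maps that send $\Gamma_0\setminus\{0\}$ outside $W_t$ and extend to some $\varphi$ with $\varphi(P)\subseteq K$. By Fact 2.1, the expectation is at most $\operatorname{vol}(D)$.

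Translating such a $\varphi(P)$ by any vector of $K/t$ keeps it inside $K_t$. Fubini's theorem gives
$$\operatorname{vol}(D)\cdot t^{-n}V\le V_t^r\,w_t(P)\le e^nV^r\,w_t(P).$$

For a ball there are more admissible translations. Rescale so that $K$ is the unit ball about the origin. Every $y$ with $|y|^2\le1/t$ and $|\langle x,y\rangle|\le1/(2t)$ for all $x\in\varphi(P)$ is admissible. Let $y$ be Gaussian with covariance $I/(4nt)$. The first condition holds with probability at least $3/4$, and each of the others with probability at least $2/3$.

The Khatri–Šidák lemma [Sid67] says that a symmetric slab and a symmetric convex set are positively correlated under Gaussian measure. So all the conditions hold with probability at least $\frac34(\frac23)^{2n}$. The Gaussian density is at most $(2nt/\pi)^{n/2}$, and the unit ball has volume at most $(2\pi e/n)^{n/2}$. The admissible translations thus have volume at least $(c/\sqrt t)^n\operatorname{vol}(K)$. ∎

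There are infinitely many patterns of each size. The index factor in (1) lets us sum over them.

**Lemma 2.7** (Summing over patterns). *Let $r+k+2\le n$. The patterns of rank $r$ that have $r+k$ points and weight at most $\beta^n$ have total weight at most $2\cdot3^{rk}\beta^{\,n-r-k-2}$.*

*Proof.* Represent each pattern by a reduced matrix, of index $m$ say. By duality, the number $N_r(m)$ of lattices containing $\mathbb Z^r$ with index $m$ equals the number of sublattices of index $m$. Hermite normal form gives $N_r(m)=\sum_{d\mid m}d^{r-1}N_{r-1}(m/d)$, so $N_r(m)\le m^r$ by induction.

Each such lattice has at most $3^rm$ points in $[-1,1]^r$. Hence there are at most $3^{rk}m^{r+k}$ reduced matrices of index $m$. By (1), each pattern in question has weight at most
$$\min\{m^{-n},\beta^n\}\le m^{-(r+k+2)}\beta^{\,n-r-k-2}.$$
Now sum over $m$. ∎

### 2.3 Two Kinds of Unlikely Pattern

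#### 2.3.1 Wide Patterns

The *$j$-width* of a matrix is the largest $k$ such that some $k$ rows contain $j$ invertible $k\times k$ submatrices on disjoint sets of columns. Every smaller value of $k$ is then also attained. A matrix of small width is sparse modulo a small subspace.

**Lemma 2.8.** *Suppose $A$ has $j$-width $k$. Then there is a subspace $U$, spanned by $k$ rows and $jk$ unit vectors, such that each row of $A$ lies in the span of $U$ and at most $j-1$ further unit vectors.*

*Proof.* Take $k$ rows and column sets $J_1,\dots,J_j$ that attain the width. Let $U$ be spanned by these rows and by the unit vectors indexed by $J=\bigcup_iJ_i$.

Let $a$ be another row. For each $i$, subtract a combination of the chosen rows from $a$ to obtain a vector $a^{(i)}$ that vanishes on $J_i$. Suppose each $a^{(i)}$ has at least $j$ nonzero entries outside $J$. Then we can select one such entry from each $a^{(i)}$, in distinct columns. Adding the row $a$ and these columns enlarges all $j$ invertible submatrices, which contradicts maximality. So some $a^{(i)}$ has at most $j-1$ nonzero entries outside $J$. ∎

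**Lemma 2.9.** *Let $j\ge3$. If $P$ has a $k\times r$ matrix of $j$-width $k$, then $w_t(P)\le(e/j)^{nk/2}$.*

*Proof.* Let $A_1,\dots,A_j$ be the invertible submatrices, and let $m$ be the index. In (1), condition on the basis points outside their columns. The tuple of the $k$ non-basis points is then a constant plus a sum of $j$ independent vectors in $\mathbb R^{nk}$. The $i$th vector is uniform on a set of volume
$$|\det A_i|^nV_t^k\ge m^{-n}V_t^k.$$
By Corollary 2.3(a), the tuple lies in $K_t^k$ with probability at most $(e/j)^{nk/2}m^n$. ∎

#### 2.3.2 Chains

A pattern is a *chain of length $s$* if it is a disjoint union
$$P=B_0\cup B_1\cup\dots\cup B_s\cup\{p_1,\dots,p_s\}$$
with the following properties.

1. The set $B=B_0\cup\dots\cup B_s$ is a basis, and $B_1,\dots,B_s$ are nonempty.
2. For each $i\ge1$, we have $p_i\equiv\sum_{b\in B_i}a_b\,b$ modulo the linear span of $B_0\cup\dots\cup B_{i-1}$, with every $a_b\ne0$.
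3. Call step $i$ a *reflection* if $B_i=\{b\}$ and $a_b=-1$, and call $p_i+b$ its *sum*. Different reflections have different sums.

**Lemma 2.10.** *A chain of length $s$ has weight at most $s\,\gamma^{n(s-1)}$.*

*Proof.* Let $m_i$ be the least common denominator of the $a_b$ with $b\in B_i$. Every element of the group generated by $B$ and $p_1,\dots,p_{i-1}$ has integer coordinates on $B_i$. Adjoining $p_i$ therefore enlarges this group by an index of at least $m_i$. Hence $m_B\ge\prod_im_i$.

In (1), reveal the points of $B_0,B_1,\dots$ in order. Let $\pi_i$ be the conditional probability that $\varphi(p_i)\in K_t$, given the earlier blocks. There are four cases.

- Suppose $|B_i|\ge2$. Condition on all but two of its points, whose coefficients are $a,a'$. Apply Corollary 2.3(a) to the sets $aK_t$, $a'K_t$, $-K_t$. This gives $\pi_i\le(\sqrt3/2)^n|aa'|^{-n/3}\le\gamma^nm_i^n$.
- Suppose $B_i=\{b\}$ and $a_b\ne\pm1$. Then $\pi_i\le\min\{1,|a_b|^{-n}\}$. Either $m_i\ge2$ or $|a_b|\ge2$, so $\pi_i\le2^{-n}m_i^n$.
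- Suppose $B_i=\{b\}$ and $a_b=1$. The vector $v=\varphi(p_i-b)$ is already determined, and $\varphi\in\mathcal A_t$ requires $v\notin W_t^-$. In that case $\pi_i=g_t^-(v)\le\gamma^n$.
- Suppose step $i$ is a reflection. The vector $v=\varphi(p_i+b)$ is already determined, and $\pi_i=g_t^+(v)\le\gamma^n$ unless $v\in W_t^+$.

If $\varphi\in\mathcal A_t$, then at most one reflection has its sum mapped into $W_t^+$. Otherwise a nonzero element of $\Gamma_0$ would be mapped into $W_t^+-W_t^+$. A union bound over the position of this one exceptional step gives
$$\Pr[\varphi\in\mathcal A_t]\le s\,\gamma^{n(s-1)}\prod_im_i^n.$$
The lemma follows from (1). ∎

### 2.4 The Structure Theorem

Let $r^*=\lfloor n-50n/\ln n\rfloor$.

**Theorem 2.11.** *With probability at least $1-e^{-cn}$, the event $\mathcal E$ holds and every cluster $X$ of rank $r\le r^*$ has a partition $X=B\cup Y\cup Z$ such that:*

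1. *$B$ is affinely independent and $|B|=r$;*
2. *there is an injection $y\mapsto b(y)$ from $Y$ to $B$ for which $y+b(y)$ takes at most $C\ln r$ values;*
3. *$|Z|\le C\sqrt r$.*

*In particular, $|X|\le2r+C\sqrt r$.*

*Proof.* Let $r_0$ be a large absolute constant. For $r<r_0$, take $Y=\emptyset$ and use Lemma 2.4. For $r_0\le r\le r^*$, set
$$t=r,\qquad j=\lfloor r^{1/4}\rfloor,\qquad k=\lceil\ln r\rceil+2,\qquad s=\Big\lceil\frac8{\ln(1/\gamma)}\Big\rceil k.$$
Then $(er)^ne^{-kn}\le e^{-n}$. For large $r_0$ we also have $(j+1)k+sj\le\sqrt r$.

**Excluding wide patterns.** We claim that
$$(n-r-k-2)\ln(j/e)\ge5n.$$
If $r\le n/2$, the two factors are at least $n/3$ and $15$. If $r>n/2$, they are at least $25n/\ln n$ and $(\ln n)/5$.

By Lemmas 2.7 and 2.9, the patterns that have a $k\times r$ matrix of $j$-width $k$ therefore have total weight at most
$$2\cdot3^{rk}(e/j)^{k(n-r-k-2)/2}\le2e^{-kn}.$$

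**Excluding chains.** By Lemma 2.10, a chain of length $s$ has weight at most $\gamma^{ns/2}\le e^{-4kn}$. For each rank $r'\le\sqrt r$, Lemma 2.7 bounds the total weight of these chains by
$$2\cdot3^{r's}e^{-4k(n-r'-s-2)}\le2e^{-kn}.$$

Apply Lemma 2.6 and sum over $r$ and $r'$. With probability at least $1-e^{-cn}$, the event $\mathcal E$ holds and none of these patterns has a copy. Fix such a lattice.

**Finding the partition.** Let $X$ be a cluster of rank $r\in[r_0,r^*]$, identified with its pattern. Let $B$ be a basis. The matrix of $X$ has $j$-width less than $k$. By Lemma 2.8, there is a subspace $F_0$ spanned by at most $(j+1)k$ points of $X$ such that
$$\text{every point of }X\text{ lies in the span of }F_0\text{ and at most }j-1\text{ points of }B.\tag{2}$$

Let $B_0\subset X$ be a basis of $F_0$. Starting from $B_0$, extend a chain inside $X$ by steps with $|B_i|\le j$ for as long as possible. After $s$ steps its rank would be at most $\sqrt r$, so the process stops earlier. Let $F$ be the span of the final chain. Then $\dim F\le\sqrt r$. Put
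$$Z=(X\cap F)\setminus B,\qquad Y=X\setminus(B\cup F).$$

Take $y\in Y$. By (2), there is a minimal nonempty set $B'\subseteq B$, of size less than $j$, with $y\in F+\operatorname{span}B'$. By minimality, $B'$ is independent modulo $F$ and all coefficients of $y$ on $B'$ are nonzero. Since $(B',y)$ does not extend the chain, it must be a reflection whose sum has already been used. Thus $y\equiv-b(y)\pmod F$ for some $b(y)\in B$, and $y+b(y)$ takes fewer than $s$ values.

If $b(y)=b(y')$ with $y\ne y'$, then $y'\equiv y\pmod F$, and $(\{y\},y')$ would extend the chain. So the map is injective.

**Bounding $Z$.** Let $f(r)$ be the largest size of a cluster of rank at most $r$. We have shown that a cluster of rank $r\in[r_0,r^*]$ has at most $2r+f(\sqrt r)$ points. With Lemma 2.4 as the base case, induction gives $f(r)\le Cr$ for $r\le r^*$. Hence $|Z|\le f(\sqrt r)\le C\sqrt r$. ∎

## 3 Max Load

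### 3.1 Optimal Max Load

The pattern consisting of $r$ independent points has weight at most one. Each independent cluster of size $r$ gives $r!$ copies of it. So Lemma 2.6 yields, for $2\le r\le n$,
$$\Pr[\mathcal E\text{ holds and some cluster has rank at least }r]\le\frac{(er)^nV^{r-1}}{r!}.\tag{3}$$

*Proof of the upper bound in Theorem 1.1.* Write $\lambda=\lambda(\delta)$.

Suppose first that $\lambda\le n/20$. Let $r=\lceil10\lambda\rceil+1$, so that $r\le12\lambda\le r^*$. Since $\lambda\le\delta^{-2}$ and $\delta\le1/2$,
$$1+\ln r-\delta(r-1)\le1+\ln12-8\ln(1/\delta)\le-1.$$
Thus (3) is at most $e^{-n}$, and Theorem 2.11 gives $M(K,\Lambda)=O(\lambda)$.

It remains to prove that $M(K,\Lambda)=O(n)$ whenever $V\le1$. Cut $K$ by parallel hyperplanes into $O(1)$ convex bodies of volume at most $e^{-110}$. For each piece, the logarithm of the bound (3) at $r=r^*$ is at most
$$n+r+(n-r)\ln r-110(r-1)\le2n+51n-55n=-2n.$$
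By Theorem 2.11, each piece has max load $O(n)$ with probability at least $1-e^{-cn}$. Adding these bounds finishes the proof. ∎

The lower bound is proved in Appendix A.

### 3.2 Linear Hashing over Large Prime Fields

**Corollary 3.1.** *Fix $n$, $\delta$ and $K$ as in Theorem 1.1, and fix $1\le\ell<n$. For a prime $p$, let $S_p\subset\mathbb F_p^n$ be the reduction of $\mathbb Z^n\cap p^{\ell/n}K$, so that $|S_p|\sim e^{-\delta n}p^\ell$. Let $h:\mathbb F_p^n\to\mathbb F_p^\ell$ be a uniformly random linear map. As $p\to\infty$, with probability at least $1-e^{-cn}-o(1)$,*
$$\max_y|h^{-1}(y)\cap S_p|\le C\min\{n,\lambda(\delta)\}.$$

*Proof.* With probability $1-o(1)$ the map $h$ is surjective. Then
$$\Lambda_h=p^{-\ell/n}\{x\in\mathbb Z^n:h(x)=0\}$$
has covolume one, and the max load is at most $M(K,\Lambda_h)$. The equidistribution of Hecke points [COU01, GM03] says that the law of $\Lambda_h$ converges weakly to Haar measure. Since $K$ is compact, the set of lattices with $M(K,\Lambda)\le T$ is open. The claim follows from Theorem 1.1 and the portmanteau theorem. ∎

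## 4 List Decodability of Random Lattices

To find the leading constant we must account for the reflections in Theorem 2.11. Many reflections in one point restrict the position of the translate, and this lowers the possible rank.

*Proof of the upper bounds in Theorem 1.2.* Assume $\eta\le1$. Let $\alpha=1/2$ if $K$ is a Euclidean ball, and $\alpha=1$ otherwise. Write $\lambda=\lambda(\delta)$, and let $o(1)$ refer to $\delta\to0$ with $\eta$ fixed. Note that $\ln\lambda=(1+o(1))\delta\lambda$.

**The rank.** By Lemma 2.6, the probability that $\mathcal E$ holds and some cluster has rank at least $r$ is at most
$$\exp\big(n[\alpha\ln r+C-\delta(r-1)]\big).$$
At $r=\lceil(\alpha+\eta/2)\lambda\rceil\le r^*$, this is at most $e^{-n}$. We may therefore assume that every cluster has smaller rank and satisfies Theorem 2.11.

**Reflections.** For $4\le u\le r\le n$, let $P_{r,u}$ be the pattern with basis $e_1,\dots,e_r$ and further points $e_1+e_2-e_i$ for $3\le i\le u$. In (1), the sum $\varphi(e_1+e_2)$ has density $g_r^+/V_r$. Corollary 2.3(b) gives
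$$w_r(P_{r,u})\le\frac1{V_r}\int(g_r^+)^{u-1}\le\Big(\frac e{u-1}\Big)^{n/2}.$$
By Lemma 2.6, outside an event of probability $n^2e^{-n}$, the pattern $P_{r,u}$ has a copy only if
$$\delta(r-1)\le\alpha\ln r-\tfrac12\ln(u-1)+C.\tag{4}$$

Now let $X=B\cup Y\cup Z$ be a cluster of rank $r$. If $|Y|\le\eta\lambda/4$, then $|X|\le(\alpha+\eta)\lambda$ and we are done.

Otherwise, some value $w=y+b(y)$ is shared by $u\ge\lambda^{1-o(1)}$ elements of $Y$. The point $w/2$ lies in the affine span of $B$. So we can exchange it for some $b_0\in B$ and keep an independent set. Choose $b_1\ne b_0$ among the $u$ points $b(y)$, and replace $w/2$ by $w-b_1$. The resulting set
$$\{w-b_1\}\cup(B\setminus\{b_0\})$$
is independent and contained in $X$. Together with $u-2$ further points $w-b(y)$, it forms a copy of $P_{r,u}$.

By (4), we get $r\le(\alpha-\frac12+o(1))\lambda$. Since $2\alpha-1\le\alpha$,
$$|X|\le2r+C\sqrt r\le(\alpha+\eta)\lambda.\qquad∎$$

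For the power-constrained adversarial channel, whose list decoding capacity is $\frac12\ln(P/N)$ nats per coordinate, we obtain the following.

**Corollary 4.1.** *Let $P>N>0$ and $\eta>0$. For all sufficiently small $\delta$ and all $n\ge n_0(\delta,\eta)$, some lattice coset contains a code such that:*

- *all codewords have norm at most $\sqrt{nP}$;*
- *the rate is at least $\frac12\ln(P/N)-\delta$;*
- *every ball of radius $\sqrt{nN}$ contains at most $(\frac12+\eta)\ln(1/\delta)/\delta$ codewords.*

*Proof.* Scale a lattice from Theorem 1.2 so that its covolume is $e^{\delta n}$ times the volume of a ball of radius $\sqrt{nN}$. By averaging, some coset has at least $(P/N)^{n/2}e^{-\delta n}$ points of norm at most $\sqrt{nP}$. ∎

## Appendix A. Lower Bound via the Second Moment

Here $K$ has volume $V=e^{-\delta n}$, and $E=(E_1,E_2,\dots)$ denotes a tuple of independent uniform points of $K$. We need the following consequence of the geometric Brascamp–Lieb inequality.

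**Fact A.1** ([Bal89, Bar98]). *Let $G$ be a $d\times N$ matrix of rank $d$. Let $c_i$ be the diagonal entries of the orthogonal projection onto $\ker G$. Every section of $K^N$ parallel to $(\ker G)\otimes\mathbb R^n$ has volume at most $V^{N-d}\prod_ic_i^{-nc_i/2}$. Hence the density of $GE$ is at most*
$$V^{-d}\det(GG^{\mathsf T})^{-n/2}\prod_ic_i^{-nc_i/2}.$$

Define $\kappa_d=\min\{(d+1)^{-1/4},\ e/\sqrt d\}$.

**Lemma A.2.** *Let $A$ be an integer matrix with $d\ge1$ linearly independent rows, each summing to zero. The density $\rho_A$ of $AE$ satisfies $\|\rho_A\|_2^2\le V^{-d}\kappa_d^{\,n}$.*

*Proof.* Let $\omega_i$ be the diagonal entries of the orthogonal projection onto the row space of $A$, so that $\sum_i\omega_i=d$. Put
$$H=\ln\det(AA^{\mathsf T}),\qquad\Delta=\sum_i\omega_i(1-\omega_i).$$

The quantity $\|\rho_A\|_2^2$ is the density at zero of $AE-AE'$, where $E'$ is an independent copy of $E$. Apply Fact A.1 to $G=[A\mid-A]$. The numbers $c_i$ are the numbers $1-\omega_i/2$, each appearing twice. We obtain
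$$\|\rho_A\|_2^2\le V^{-d}\exp\Big(\frac n2\Big[\sum_i\psi(\omega_i)-H\Big]\Big),$$
where $\psi(x)=-(2-x)\ln(1-x/2)-x\ln2$. Since $\psi(0)=\psi(1)=0$ and $\psi''\ge-1$ on $[0,1]$, we have $\psi(x)\le x(1-x)/2$. It therefore suffices to prove
$$H-\Delta/2\ge\max\{\tfrac12\ln(d+1),\ \ln d-2\}.\tag{5}$$

We first show that $H\ge\Delta$ for every integer matrix of full row rank. By Cauchy–Binet, $\mu(J)=e^{-H}\det(A_J)^2$ is a probability distribution on $d$-sets of columns, with marginals $\omega_i$. Integrality, and Hadamard's inequality applied to $(AA^{\mathsf T})^{-1/2}A_J$, give
$$e^{-H}\le\mu(J)\le\prod_{i\in J}\omega_i\qquad\text{whenever }\mu(J)>0.$$
Taking logarithms and averaging over $\mu$ gives $H\ge\sum_i\omega_i\ln(1/\omega_i)\ge\Delta$.

The columns of $A$ sum to zero, so each is spanned by the others. Each member of a column basis can thus be exchanged for another column. This gives at least $d+1$ nonzero maximal minors, so $H\ge\ln(d+1)$. Together with $H\ge\Delta$, it proves the first bound in (5).

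For the second bound, choose $i$ with $1-\omega_i\le\Delta/d$ and delete column $i$. The rank is unchanged, and the Gram determinant is multiplied by $1-\omega_i>0$. The other numbers $\omega_l$ do not decrease, and their total increase is $\omega_i$. So $\Delta$ changes by at most $2$. Applying $H\ge\Delta$ to the smaller matrix gives
$$H\ge\ln(d/\Delta)+\Delta-2.$$
Since $\Delta/2\ge\ln\Delta$, the second bound follows. ∎

**Proposition A.3.** *For each $0<\eta\le1/10$ there is $T_0$ such that the following holds. Suppose the integer $T$ satisfies $T_0\le T\le\eta n/100$ and*
$$T\Big(\delta+\frac{\ln(12T^2)}n\Big)\le\big(\tfrac12-2\eta\big)\ln T.\tag{6}$$
*Then $M(K,\Lambda)\ge T$ with probability at least $1-4Te^{-n/10}$.*

*Proof.* Let $f$ be the density of $(E_2-E_1,\dots,E_T-E_1)$, namely
$$f(v_2,\dots,v_T)=V^{-T}\operatorname{vol}\Big(K\cap\bigcap_i(K-v_i)\Big).$$
It is continuous and compactly supported. Let $N$ be the sum of $f$ over all linearly independent $(T-1)$-tuples in $\Lambda$. Then $\mathbb EN=1$, and $N>0$ implies $M(K,\Lambda)\ge T$. By Chebyshev's inequality, it suffices to bound $\operatorname{Var}N$.

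**Expanding the variance.** Let $L\subset\mathbb Z^T$ be the lattice of vectors with coordinate sum zero. A pair of tuples defines a homomorphism $L\oplus L\to\Lambda$. Its kernel $R$ is a primitive sublattice of some rank $d<T$, and it meets each summand trivially. A basis of $R$ is therefore a matrix $[A\mid A']$ in which, for $d\ge1$, both halves satisfy the hypothesis of Lemma A.2.

Apply Fact 2.1 to a basis of $(L\oplus L)/R$. The pairs with kernel $R$ contribute at most $I(R)$ to $\mathbb EN^2$, where $I(R)$ is the value at zero of the continuous density of $AE+A'E'$. The kernel $R=0$ contributes $1$. Hence
$$\operatorname{Var}N\le\sum_{R\ne0}I(R).$$

**Bounding one term.** Let $m$ be the largest absolute value of a $d\times d$ minor of $[A\mid A']$. After permuting columns, write the matrix as $S\,[\mathrm{Id}\mid Q]$ with $|\det S|=m$. The entries of $Q$ lie in $[-1,1]$, and its minors are multiples of $1/m$. Let $k$ be the $2$-width of $Q$. We claim that
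$$I(R)\le V^{-d}\min\{m^{-n},\ (\sqrt3/2)^{nk},\ \kappa_d^{\,n}\}.\tag{7}$$

Conditioning on the variables multiplied by $Q$ gives
$$I(R)\le m^{-n}V^{-d}\sup_y\Pr[y-QE\in K^d].$$
This proves the first bound. For the second, retain only $k$ rows that attain the width, and condition on the variables outside the two invertible submatrices. Corollary 2.3(a) bounds the probability by $(\sqrt3/2)^{nk}m^{2n/3}$. The third bound follows from $I(R)\le\|\rho_A\|_2\|\rho_{A'}\|_2$ and Lemma A.2.

**Counting the terms.** Since $R$ is primitive, it is determined by $Q$ and the $d$ selected columns. Primitivity also shows that an integer row vector $u$ makes $uQ$ integral exactly when $u$ lies in the row lattice of $S$. So $\mathbb Z^{2T-d}$ and the rows of $Q$ generate a lattice $\Gamma$ in which $\mathbb Z^{2T-d}$ has index $m$.

A subspace of dimension $a$ contains at most $3^am$ points of $\Gamma\cap[-1,1]^{2T-d}$. To see this, project it injectively onto $a$ coordinates and count each coset of the integer lattice separately. For fixed $d,m,k$, there are therefore at most:

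- $(2T)^d$ choices for the selected columns;
- $m^{2T}$ choices for $\Gamma$;
- $(3^{2T}m)^k(2T)^{2k}$ choices for the subspace $U$ of Lemma 2.8;
- $2T\cdot3^{3k+1}m$ choices for each row of $Q$, since it lies in the span of $U$ and one unit vector.

As $k\le d<T$, the total is at most $(12T^2)^d\,m^{4T}e^{10Tk}$.

**Summing.** Take the geometric mean of the three bounds in (7), with weights $\eta$, $\eta$ and $1-2\eta$. Since $T\le\eta n/100$,
$$\sum_{m\ge1}m^{4T-\eta n}\le2,\qquad\sum_{k\ge0}e^{10Tk}(\sqrt3/2)^{\eta nk}\le2.$$
With $\xi=\delta+\ln(12T^2)/n$, we obtain
$$\operatorname{Var}N\le4\sum_{d=1}^{T-1}\exp\Big(-n\big[(1-2\eta)\ln(1/\kappa_d)-\xi d\big]\Big).$$

Suppose $d\ge e^{2/\eta}$. By (6) and the monotonicity of $(\ln x)/x$, we have $\xi d\le(\frac12-2\eta)\ln d$. The bracket is then at least $\eta\ln d-1\ge1$.

Suppose $d<e^{2/\eta}$. For large $T_0$, (6) gives $\xi d\le0.03$. The bracket is then at least $0.2\ln2-0.03>0.1$. Thus $\operatorname{Var}N\le4Te^{-n/10}$. ∎

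*Proof of the lower bound in Theorem 1.1.* Take $\eta=1/10$ and $T=\lfloor\min\{n,\lambda(\delta)\}/1000\rfloor$. If $T$ is bounded by a constant, the claim follows from $M(K,\Lambda)\ge1$.

Otherwise $\delta$ is small, and the monotonicity of $x/\ln x$ gives $\delta T\le(\ln T)/500$. We also have $T\ln(12T^2)/n\le6(\ln T)/1000$. So (6) holds, and Proposition A.3 applies. ∎

*Proof of the lower bound in Theorem 1.2.* Fix $\eta\le1/10$ and take $T=\lfloor(\frac12-3\eta)\lambda(\delta)\rfloor$. As $\delta_0\to0$, we have
$$\delta T=(\tfrac12-3\eta+o(1))\ln T\qquad\text{and}\qquad T=o(n).$$
So (6) holds, and Proposition A.3 gives $M(K,\Lambda)\ge(\frac12-4\eta)\lambda(\delta)$. Rescaling $\eta$ completes the proof. ∎
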